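# String graphs have doubly logarithmic chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pawlik, Kozik, Krawczyk, Lasoń, Micek, Trotter and Walczak constructed triangle-free intersection graphs of $n$ segments, and of many other plane shapes, with chromatic number $\Omega(\log\log n)$. We prove that this is optimal for all shapes at once: every triangle-free string graph on $n$ vertices has chromatic number $O(\log\log n)$. More generally, string graphs of clique number at most $\omega$ have chromatic number $(\log\log n)^{O_\omega(1)}$. The best previous bounds were $O_\omega(\log n)$ for segments and $(\log n)^{O(\log\omega)}$ for strings.

## 1. Introduction

A *string graph* is the intersection graph of a finite family of curves, or equivalently of arc-connected sets, in the plane. Pawlik et al. [12, 13] realized Burling's triangle-free graphs [2] by segments and by many other shapes. These graphs have chromatic number $\Theta(\log\log n)$. The authors asked for the asymptotic maximum chromatic number of a triangle-free family of $n$ segments [13, Problem 1].

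For fixed clique number $\omega$, the best known bounds were as follows.

- **Strings.** Fox and Pach [6] proved $\chi\le(\log n)^{O(\log\omega)}$. Fox, Pach and Suk [7] refined this polylogarithmic bound.
- **Segments.** The bound $\chi=O(\log n)$ follows from McGuinness [11] for $\omega=2$ and from Suk [17] in general. The gap between $\log\log n$ and $\log n$ is still recorded in [18].
- **Special shapes.** The bound $O(\log\log n)$ holds for triangle-free rectangular frames (Krawczyk, Pawlik and Walczak [8]) and triangle-free L-shapes (Walczak [20]). Powers of $\log\log n$ suffice for rectangle and subtree overlap graphs [9]. Walczak [20] lists triangle-free segments, and L-shapes of bounded clique number, as open cases.
- **Lower bound.** Krawczyk and Walczak [9] constructed string graphs with $\chi=\Omega_\omega((\log\log n)^{\omega-1})$.

Logarithms are to base 2, and $n\ge16$ throughout.

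**Theorem 1.** *Every triangle-free string graph on at most $n$ vertices has chromatic number $O(\log\log n)$.*

**Theorem 2.** *For every $\omega$ there is a constant $e_\omega$ such that every string graph on at most $n$ vertices with clique number at most $\omega$ has chromatic number at most $(\log\log n)^{e_\omega}$.*

By [9], the exponent must be at least $\omega-1$. We do not determine its optimal value for $\omega\ge3$. Theorem 1 and the constructions in [12, 13] give the following.

**Corollary 3.** *The maximum chromatic number of a triangle-free family of $n$ segments is $\Theta(\log\log n)$. The same holds for $n$ copies, under translation and independent horizontal and vertical scaling, of any arc-connected compact set that is not an axis-aligned rectangle.*

Theorem 1 also gives an independent set of size $\Omega(n/\log\log n)$ in every $n$-vertex triangle-free string graph.

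**Method.** We expose the graph in $O(\log n)$ steps along a tree decomposition. At each of $O(\log\log n)$ scales we divide time into windows, and we mark a set of small chromatic number in every window. The marks ensure that an unmarked vertex has unmarked neighbours in only a few earlier windows. To achieve this, the exposure is steered adaptively by small sets of "anchor" vertices (Section 5). The main geometric input is a lemma on strings that meet a given family of disjoint curves (Section 4).

The proof relies on the recent theorem of Abrishami et al. [1] that cliques and Burling graphs are the only obstructions to colouring string graphs. The use of anchors to find a subdivided $K_{3,3}$ is inspired by the multicovers of Chudnovsky, Scott and Seymour [3]. Breadth-first layering is a standard device going back to Gyárfás and McGuinness.

## 2. Preliminaries

Fix $\omega\ge2$. From now on, $G$ is a string graph with at most $n$ vertices and clique number at most $\omega$. We identify vertex sets with induced subgraphs. Connected sets are nonempty. Two sets are *anticomplete* if they are disjoint and no edge joins them.

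The graph $G$ has a *model* [10]. This is a planar graph $H$ with connected *regions* $R_v\subseteq V(H)$, for $v\in V(G)$, such that distinct $u,v$ are adjacent exactly when $R_u\cap R_v\ne\emptyset$. Write $R_K=\bigcup_{v\in K}R_v$.

A *pin* is a connected subset $P$ of some region $R_v$. We fix one such $v$ as its *owner*. A vertex $z$ *meets* $P$ if $R_z\cap P\ne\emptyset$. For a family $\mathcal P$ of pins, $U(\mathcal P)$ is the set of vertices meeting some member of $\mathcal P$.

We use these known results.

- **(T1)** (Sinden [16]) The graph obtained from $K_{3,3}$ by subdividing every edge once is not a string graph.
- **(T2)** (Robertson and Seymour [14]) A planar graph of radius $\rho$ has treewidth at most $3\rho+1$.
- **(T3)** (Rok and Walczak [15]) Outerstring graphs of clique number at most $\omega$ have chromatic number at most some $f=f(\omega)$. These are the intersection graphs of curves in a disk that each start on its boundary.
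- **(T4)** (Walczak [19]) For every $\varepsilon>0$, some Burling graph has nonnegative vertex weights such that every independent set has less than an $\varepsilon$ fraction of the total weight.
- **(T5)** (Abrishami et al. [1, Theorem 1.1]) For every Burling graph $B$, string graphs with clique number at most $\omega$ and no induced copy of $B$ have bounded chromatic number.

**Lemma 4.** *If $G$ has a random independent set containing each vertex with probability at least $\varepsilon$, then $\chi(G)$ is bounded in terms of $\omega$ and $\varepsilon$.*

*Proof.* For every weighting of $G$, some independent set has at least an $\varepsilon$ fraction of the weight. So $G$ has no induced copy of the graph in (T4), and (T5) applies. ∎

Put $b=\lceil2\log(4n)\rceil$. For an integer $C\ge1$, call a vertex set *$C$-graded* if it has a proper colouring by $\{0,\dots,b\}$ in which every vertex sees, on its neighbours, at most $C$ colours smaller than its own. The next lemma is a standard argument about local colourings; compare [5].

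**Lemma 5.** *A $C$-graded set in $G$ has chromatic number $O(C^2\log\log n)$. Its chromatic number is also bounded in terms of $\omega$ and $C$ alone.*

*Proof.* Choose each colour independently with probability $1/(C+1)$. Keep a vertex if its colour is chosen and none of the smaller colours it sees is chosen. The kept set is independent and contains each vertex with probability at least $1/(3(C+1))$. Lemma 4 gives the second statement.

Whether a vertex is kept depends only on its colour and the set of smaller colours it sees. There are at most $(b+2)^{C+1}$ such pairs. Hence $O(C^2\log b)$ independent trials cover all vertices with positive probability. ∎

**Codes.** Our induction needs a relaxed clique number. A *code* assigns to every vertex $v$ a partial function $\varphi_v$ from a finite set of variables to $\{0,1\}$. The pairs (variable, value) in $\varphi_v$ are the *literals* of $v$. Two vertices are *compatible* if their functions agree on their common domain.

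A *$(k,q)$-code* is a code in which every vertex has at most $q$ literals and there is no clique of $k+1$ pairwise compatible vertices. The empty code is an $(\omega,0)$-code of $G$.

**Lemma 6.** *If $G$ has a $(1,q)$-code, then $\chi(G)$ is bounded in terms of $\omega$ and $q$.*

*Proof.* Assign values to all variables uniformly at random. The vertices that agree with the assignment form an independent set. Apply Lemma 4 with $\varepsilon=2^{-q}$. ∎

## 3. Reduction to two propositions

Let $\mathcal P$ be a family of $m$ pairwise disjoint pins. An *obstacle system* for $\mathcal P$ is a family of connected subsets of $U(\mathcal P)$, called *obstacles*, with two properties:

- every obstacle has between $2$ and $3\omega$ vertices;
- at most $7m^4$ obstacles are pairwise anticomplete.

A subset of $U(\mathcal P)$ is *clear* if it contains no obstacle.

**Proposition A.** *For $2\le k\le\omega$ and $q\ge0$ there is $q'=q'(k,q)$ with the following property. Suppose that $G$ has a $(k,q)$-code, and that for every literal the vertices having that literal are $\eta$-colourable, where $\eta\ge1$. Then every family of disjoint pins has an obstacle system in which each clear set can be partitioned into at most $4\eta^q$ sets, each having a $(k-1,q')$-code.*

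**Proposition B.** *Let $2\le\xi\le\log n$ be an integer. Suppose that every closed neighbourhood in $G$ is $\xi$-colourable. Suppose also that every family of disjoint pins has an obstacle system whose clear sets are $\xi$-colourable. Then $V(G)$ is the union of $O(\xi^2\log\log n)$ sets that are $\xi^{O(1)}$-graded. The implied constants depend only on $\omega$.*

*Proof of Theorem 1.* Apply Proposition A to the empty code, with $\omega=k=2$ and $q=0$. By Lemma 6, clear sets have bounded chromatic number. Closed neighbourhoods are bipartite. So for large $n$, Proposition B applies with $\xi$ an absolute constant. It covers $V(G)$ by $O(\log\log n)$ sets that are $O(1)$-graded. Each has bounded chromatic number by Lemma 5. ∎

*Proof of Theorem 2.* Write $\lambda=\log\log n\ge2$. We prove that if $G$ has a $(k,q)$-code with $k\le\omega$, then $\chi(G)\le\lambda^{O(1)}$, with exponent depending on $\omega,k,q$. The theorem is the case $(k,q)=(\omega,0)$. We use induction on $k$ and, for fixed $k$, on $q$. The case $k=1$ is Lemma 6, so let $k\ge2$.

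Consider the vertices having a given literal. Deleting that literal gives them a $(k,q-1)$-code. So they are $\eta$-colourable for some $\eta\le\lambda^{O(1)}$. If $q=0$, take $\eta=1$.

On the neighbours of a vertex $v$ that are compatible with $v$, the given code is a $(k-1,q)$-code. Every other neighbour has the negation of one of the literals of $v$. So closed neighbourhoods have chromatic number at most $\lambda^{O(1)}$. By Proposition A and induction, so do clear sets.

Thus for large $n$, Proposition B applies with $\xi\le\lambda^{O(1)}$. The first statement of Lemma 5 completes the step. Bounded values of $n$ are handled by increasing the exponent. ∎

## 4. Proof of Proposition A

Fix a family $\mathcal P$ of $m$ disjoint pins. In this section, "pin" means a member of $\mathcal P$. Each pin $P$ inherits the partial function of its owner, which we denote by $\varphi_P$.

### 4.1. Filled sets and tripods

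Extend $H$ to a triangulation of the sphere with a vertex $\infty$ lying in no region. Take its barycentric subdivision. Add to each region and each pin the midpoints of the edges with both ends in it. This preserves connectivity, intersections and containments. So we may assume that $H$ is a triangulation and that no edge joins two different pins.

For a connected set $X\subseteq V(H)\setminus\{\infty\}$, let $X^*$ be the complement of the component of $H-X$ containing $\infty$. The set $X^*$ is connected. We need two facts.

**(F1)** *A connected set disjoint from $X$ is contained in $X^*$ or disjoint from $X^*$.*

**(F2)** *If $X$ and $Y$ are disjoint connected sets avoiding $\infty$, then $X^*\cap Y^*=\emptyset$, or $Y^*\subseteq X^*\setminus X$, or $X^*\subseteq Y^*\setminus Y$.*

Fact (F1) is immediate. For (F2), suppose first that $Y\subseteq X^*$. Then $X\cup(V(H)\setminus X^*)$ is connected, contains $\infty$ and avoids $Y$. Hence it avoids $Y^*$. The case $X\subseteq Y^*$ is symmetric. In the remaining case, $X^*$ is disjoint from $Y$ and is not contained in $Y^*$, so it is disjoint from $Y^*$ by (F1).

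A *tripod* is a connected set $J\subseteq V(H)$ such that at least three pins are disjoint from $J$ and adjacent to $J$. Since $H$ has no $K_{3,3}$ minor, at most two pairwise disjoint tripods use the same three pins.

Call a $k$-vertex clique $Q\subseteq U(\mathcal P)$ *round* if $R_Q^*$ contains a tripod, and *flat* otherwise.

### 4.2. The obstacles

The obstacles are the following subsets of $U(\mathcal P)$.

- **(O1)** Two adjacent vertices, one of which owns a pin.
- **(O2)** A connected union $Q_1\cup Q_2\cup Q_3$ of flat cliques, not necessarily distinct, such that $R_{Q_1}^*\cup R_{Q_2}^*\cup R_{Q_3}^*$ contains a tripod.
- **(O3)** A set $Q\cup\{v\}$, where $Q$ is round, $v$ has a neighbour in $Q$, and $v$ meets a pin that no member of $Q$ meets.

Consider a family of pairwise anticomplete obstacles. At most $m$ of them have type (O1).

Let $K=\bigcup Q_i$ and $K'=\bigcup Q'_j$ be two of type (O2). Suppose that some $R_{Q_i}^*$ intersects some $R_{Q'_j}^*$. By (F2) we may assume $R_{Q'_j}\subseteq R_{Q_i}^*$. By (F1), $R_{K'}\subseteq R_{Q_i}^*$. Then all three filled sets of $K'$ lie in $R_{Q_i}^*$, and so does its tripod. This contradicts the flatness of $Q_i$. Hence the tripods of these obstacles are disjoint, and there are at most $2m^3$ obstacles of type (O2).

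For type (O3), fix the three pins of the tripod in $R_Q^*$ and the extra pin $P$ met by $v$. By (F2), the corresponding sets $R_Q^*$ are pairwise disjoint or strictly nested. No three are pairwise disjoint, because they contain tripods on the same pins.

Suppose that three of them form a chain $R_{Q_1}^*\subset R_{Q_2}^*\subset R_{Q_3}^*$, coming from obstacles $K_1,K_2,K_3$. Then $R_{K_1}\subseteq R_{Q_2}^*$, while $R_{K_3}$ is disjoint from $R_{Q_2}^*$. The pin $P$ intersects both $R_{K_1}$ and $R_{K_3}$ but avoids $R_{Q_2}$, contrary to (F1). A poset with no chain or antichain of size three has at most four elements. So there are at most $4m^4$ obstacles of type (O3).

The total is at most $7m^4$, so we have an obstacle system. Fix a clear set $U$. All cliques below lie in $U$.

### 4.3. Exits and the pin graph

A pin *blocks* $z\in U$ if it is compatible with $z$ and is not met by $z$. A blocking pin $P$ is an *exit* of $z$ if, for some flat clique $Q\ni z$, there is a path in $R_Q^*$ from $R_z$ to $P$ on which only the last vertex lies in a pin blocking $z$.

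**Claim 7.** *Every $z\in U$ has at most two exits.*

*Proof.* Given three exits, take the union of $R_z$ and the three paths without their last vertices. This is a tripod. The three cliques all contain $z$, so their union is an obstacle of type (O2). ∎

A pin is *good for* a clique $Q$ if it is compatible with every member of $Q$. Define a graph $\Gamma$ on the pins. Distinct pins $P,P'$ are adjacent in $\Gamma$ if there are a flat clique $Q$ and a connected set $F\subseteq R_Q^*$ such that:

- $P$ and $P'$ are good for $Q$ and adjacent to $F$;
- $F$ is disjoint from all pins that are good for $Q$.

Fix a witness $(Q,F)$ for every edge.

**Claim 8.** *The graph $\Gamma$ has an orientation with all out-degrees at most $d=6\cdot2^{(k+2)q}$.*

*Proof.* We use random sampling in the style of Clarkson and Shor [4]. Let $\Sigma$ contain each possible literal independently with probability $1/2$. Call a pin *active* if it has no literal in $\Sigma$. An edge with witness $(Q,F)$ *survives* if both its ends are active and $\Sigma$ contains the negation of every literal of every member of $Q$.

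These requirements are consistent, since both ends are good for $Q$. So each edge survives with probability at least $2^{-(k+2)q}$. If it survives, every active pin is good for $Q$, and hence $F$ avoids all active pins.

Suppose that two distinct surviving edges have witnesses $(Q,F)$ and $(Q',F')$ with $F\cap F'\ne\emptyset$. Then $F\cup F'$ is a tripod in $R_Q^*\cup R_{Q'}^*$. If $Q\cup Q'$ is connected, it is an obstacle of type (O2). Otherwise, by (F2), one of $R_Q^*$ and $R_{Q'}^*$ contains the other and therefore contains the tripod, contrary to flatness.

So the sets $F$ of the surviving edges are disjoint. The surviving edges thus form a minor of $H$, which is planar. Taking expectations, every $s$-vertex subgraph of $\Gamma$ has at most $3\cdot2^{(k+2)q}s$ edges. Hence $\Gamma$ is $d$-degenerate. ∎

Fix such an orientation and a linear order of the pins. Each $z\in U$ *selects* the following pins:

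- its exits;
- a pin $h(z)$ met by $z$, chosen compatible with $z$ if possible;
- the first pin $p(z)$ that is met by $z$ or by a neighbour of $z$ in $U$.

List the selected pins as $s_1(z),\dots,s_4(z)$, with repetitions if necessary.

### 4.4. The partition and the new code

For each literal, fix a proper $\eta$-colouring of the vertices having it. List the literals of each vertex in some order. Partition $U$ according to the following data:

- whether $h(z)$ is compatible with $z$;
- whether $z$ meets $p(z)$;
- for each $i\le q$, the colour of $z$ in the colouring of its $i$th literal (colour 1 if there is no such literal).

This gives at most $4\eta^q$ classes. Define a new code on three disjoint groups of variables.

1. There are four copies of the old variables. In copy $i$, the vertex $z$ uses $\varphi_z$, extended by the values of $\varphi_{s_i(z)}$ outside the domain of $\varphi_z$.
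2. There is a variable $(\ell,j)$ for each old literal $\ell$ and each $1\le j\le q$. If $\ell$ is the $i$th literal of $z$, then $z$ assigns 1 to $(\ell,i)$ and 0 to every other $(\ell,j)$.
3. There is a variable for each pin. The vertex $z$ assigns 0 to its exits. It assigns 1 to every pin that it meets and that is an out-neighbour in $\Gamma$ of one of its exits.

The third rule is consistent because $z$ does not meet its exits. Every vertex has at most $q'=8q+q^2+2+2d$ literals.

Suppose, for a contradiction, that some class contains a $k$-vertex clique $Q$ whose members are pairwise compatible in the new code. By rule 1 they are also pairwise compatible in the old code. Below, "compatible" refers to the old code and "good" means good for $Q$. We begin with two observations.

**(a)** *No good pin is met by every member of $Q$.* The owner of such a pin is not in $Q$, by (O1). It would therefore extend $Q$ to a clique of $k+1$ pairwise compatible vertices.

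**(b)** *A pin selected by $z\in Q$ is compatible with every other $z'\in Q$.* If $z$ and $z'$ shared an old literal, rule 2 would put it in the same position in both lists. They would then have the same colour in its colouring, although they are adjacent. So $\varphi_z$ and $\varphi_{z'}$ have disjoint domains, and (b) follows from rule 1.

**Case 1: $Q$ is round.** By (O3), for each $z\in Q$, the pins met by $z$ or its neighbours in $U$ are exactly the pins met by members of $Q$. So $p(z)$ is the same pin for all $z\in Q$. It is good by (b), since $k\ge2$. Some member of $Q$ meets it, and hence all do, as they lie in one class. This contradicts (a).

**Case 2: $Q$ is flat.** We first show that $h(z)$ is compatible with $z$ for all $z\in Q$. Otherwise, as $Q$ lies in one class, no member meets a pin compatible with itself. Take distinct $z,z'\in Q$. By (b), $h(z')$ is compatible with $z$, so it blocks $z$. Follow a path in $R_{z'}$ from $R_z$ to $h(z')$. The first pin blocking $z$ on this path is an exit of $z$. It is met by $z'$ and is compatible with $z'$ by (b), a contradiction. Consequently, each $z\in Q$ meets a good pin, namely $h(z)$.

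Let $\Delta=R_Q^*$. Colour a vertex of $\Delta$ black if it lies in a good pin, and white otherwise. Each black component lies in a single pin. Let $\mathcal T$ be the adjacency graph of the monochromatic components of $H[\Delta]$.

We claim that $\mathcal T$ is a tree. It is connected. The complement of $\Delta$ is connected, so every cycle of $H[\Delta]$ has a side containing only vertices of $\Delta$. The cycle is thus a sum modulo 2 of triangles of $H[\Delta]$. A triangle has an even number of edges between any two given monochromatic components, and hence so does every cycle. But a cycle of $\mathcal T$ would lift to a cycle with exactly one edge between two such components. This proves the claim.

For $z\in Q$, delete from $H[\Delta]$ the good pins not met by $z$, and let $z^+$ be the component containing $R_z$. The sets $z^+$ correspond to pairwise intersecting subtrees of $\mathcal T$. By the Helly property, they share a node $F$. By (a), $F$ is white.

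Each $z^+$ contains a black component, and hence one adjacent to $F$. So each $z\in Q$ meets a good pin that has a black component adjacent to $F$. Since $F$ is not a tripod, there are at most two such pins. By (a), there are exactly two, say $P$ and $P'$. Moreover, some $z\in Q$ meets $P$ but not $P'$, and some $z'\in Q$ meets $P'$ but not $P$.

We show that $P'$ is an exit of $z$. It blocks $z$, and there is a path in $\Delta$ from $R_z$ to $P'$ with all vertices but the last in $z^+$. The first pin blocking $z$ on this path is an exit of $z$. By (b) it is good, so it is disjoint from $z^+$. It must therefore be $P'$. In the same way, $P$ is an exit of $z'$.

The pair $(Q,F)$ shows that $PP'$ is an edge of $\Gamma$. By symmetry, assume it is directed from $P'$ to $P$. By rule 3, $z$ assigns 1 to $P$ and $z'$ assigns 0 to $P$. This contradicts the choice of $Q$.

So the new code is a $(k-1,q')$-code on every class. ∎

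## 5. Proof of Proposition B

In this section, implied constants depend only on $\omega$. For every family of disjoint pins, fix an obstacle system as in the hypothesis.

Split each component of $G$ into breadth-first layers $V_0,V_1,\dots$ from a vertex $v_0$. Layers of the same parity are anticomplete, and a union of pairwise anticomplete $C$-graded sets is $C$-graded. So it suffices to cover a single layer $V=V_i$.

### 5.1. Two lemmas

**Lemma 9.** *There are a family of disjoint pins, called cells, and a tree decomposition of $G[V]$ with the following properties. Each bag consists of the vertices of $V$ meeting one of at most $c=c(\omega)$ cells. The tree has maximum degree at most 3 and at most $2n$ nodes.*

*Proof.* For $i\le1$, use one bag and the single cell $R_{v_0}$. For $i\ge2$, let $X=R_{V_0\cup\dots\cup V_{i-2}}$. This set is connected, intersects every region of $V_{i-1}$, and avoids every region of $V_i$.

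Call the components of the sets $R_u\setminus X$, for $u\in V_{i-1}$, *pieces*. Each piece is adjacent to $X$. Contracting $X$ to a point and removing a small disk around it shows that the pieces form an outerstring graph. Its clique number is at most $\omega$, because pieces of the same region are disjoint. By (T3), the pieces split into $f$ families of disjoint sets.

Process these families in $f$ rounds. In each round, remove from its pieces the vertices covered in earlier rounds, and declare the remaining components to be cells. Then repeat the whole construction with $X\cup R_{V_{i-1}}$ in place of $X$ and $V_i$ in place of $V_{i-1}$.

There are $2f$ rounds in total. Every cell is adjacent to $X$ or to a cell of an earlier round. Contracting $X$ and each cell, and deleting all other vertices, gives a planar graph of radius at most $2f$. By (T2), it has a tree decomposition with bags of size at most $c=6f+2$.

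Replace each bag by the set of vertices of $V$ that meet its cells. The cells met by one vertex form a connected set in the contracted graph, and adjacent vertices meet a common cell. So this is a tree decomposition of $G[V]$.

Whenever a bag is contained in an adjacent bag, contract that edge and keep the larger bag. At most $n$ nodes remain. Finally, replace each node of degree $s>3$ by a path of $s$ copies. ∎

**Lemma 10.** *Let $\mathcal O$ be a finite nonempty set of objects, each with a support of at most $p$ vertices. Suppose a relation "vertex $a$ kills object $o$" is given. Assume that in every sequence $o_1,\dots,o_M$ of objects, repetitions allowed, there are $i\ne j$ such that a vertex in the support of $o_i$ kills $o_j$. Then some set of at most $pM^2\ln|\mathcal O|+1$ support vertices kills all objects.*

*Proof.* Sample $o_1,\dots,o_M$ independently and uniformly from any nonempty subfamily. By symmetry, the support of $o_1$ contains a vertex killing $o_2$ with probability at least $1/M^2$. So some support vertex kills at least a $1/(pM^2)$ fraction of the subfamily. Choose such vertices greedily. ∎

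### 5.2. The exposure process

Let $T$ be the tree from Lemma 9. For $v\in V$, let $T_v$ be the subtree of nodes whose bags contain $v$. We delete the nodes of $T$ in steps. *Time $t$* is the moment after $t$ steps, and the remaining components of $T$ are the *parts* at that time. The *boundary* of a part consists of the deleted nodes adjacent to it.

Let $L_0$ and $L_1$ be the least powers of two with $L_0\ge\log b$ and $L_1\ge b$. The *scales* are the powers of two from $L_0$ to $L_1$. There are $O(\log\log n)$ scales, and each scale $L$ satisfies
$$\xi\le\log n\le b\le2^L.\tag{1}$$

The deletions are governed by *requests*, each consisting of a node and a deadline. Initially every node is requested with deadline $b$. In addition, for each scale $L$, at each time $t$ divisible by $L$, every part may request up to $2^{\gamma L}$ of its nodes, with deadline $t+gL$. Here $g=2\gamma+6$, and $\gamma=\gamma(\omega)$ is a positive integer fixed in Section 5.4.

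At time $t$, a request with deadline $\tau$ has weight $2^{(t-\tau)/2}$. The weight of a subtree is the total weight of the requests for its nodes.

In one step, we do the following in every part $D$. Delete a node $s$ such that each component of $D-s$ has at most half the weight of $D$. If $D$ has two boundary nodes $u,u'$, also delete the median of $u,u',s$, which lies in $D$.

**Claim 11.** *Every part has at most two boundary nodes. At most $5^L$ nodes of a part are deleted in the following $L$ steps. Every requested node is deleted by its deadline.*

*Proof.* The median separates any two of $u,u',s$ that differ from it. This gives the first statement by induction. One step deletes at most two nodes of a part and leaves at most five components, which gives the second.

For the third, we show that every part always has weight less than 1. The initial requests weigh at most $2n\cdot2^{-b/2}\le1/2$. The further requests made by a part at any one time weigh at most
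$$\sum_{L\ge1}2^{\gamma L-gL/2}=1/7.$$
A part of weight less than 1 produces parts of weight less than $\sqrt2/2$ at the next time, and $\sqrt2/2+1/7<1$. Since a request has weight 1 at its deadline, its node is deleted by then. ∎

In particular, no parts remain from time $b$ on. A vertex $v\in V$ is *exposed* in the first step that deletes a node of $T_v$. Denote that step by $t(v)\in\{1,\dots,b\}$.

For a part $D$, let $V(D)=\{v\in V:T_v\subseteq D\}$, and let $Y_D$ be the union of its boundary bags. The sets $V(D)$ and $Y_D$ are disjoint. Every vertex of $V\setminus V(D)$ with a neighbour in $V(D)$ lies in $Y_D$. For different parts at the same time, the sets $V(D)$ are anticomplete.

Each bag is covered by the closed neighbourhoods of at most $c$ owners. So the union of two bags is $\kappa$-colourable, where $\kappa=2c\xi$. For each part $D$, fix a proper $\kappa$-colouring of $Y_D$.

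Fix an integer $r=r(\omega)\ge3$ such that any $r$ vertices of $G$ include three pairwise nonadjacent ones. It exists by Ramsey's theorem.

In Sections 5.3–5.5 we describe the construction for one scale $L$. It is carried out for all scales simultaneously. *Window $i$* is the set of vertices with $iL<t(v)\le(i+1)L$. For a part $D$ at time $iL$, let $W_D$ be the intersection of window $i$ with $V(D)$.

### 5.3. Anchors and shadows

Let $D$ be a part at time $iL$. At time $(i+1)L$ the set $W_D$ is known, and we choose a set $A_D\subseteq W_D\cup Y_D$ of *anchors*.

Call $x\in W_D$ *shadowed* if there is a monochromatic set $Y_x\subseteq Y_D$ of at most $r$ vertices, possibly empty, such that every neighbour of $x$ in $A_D$ has a neighbour in $Y_x$.

**Claim 12.** *We can choose $A_D$ of size at most $2^{O(L)}$ so that the shadowed vertices of $W_D$ are $\kappa\xi$-colourable.*

*Proof.* By Claim 11, $W_D\subseteq U(\mathcal P)$ for a family $\mathcal P$ of at most $c\,5^L$ cells. Use the obstacle system of $\mathcal P$, and put $M=7(c\,5^L)^4+1$.

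Fix a colour class $Y$ of $Y_D$. An *object* is an obstacle $K\subseteq W_D$ together with a set $Y_x\subseteq Y$ of size at most $r$ for each $x\in K$. Its support is $K\cup\bigcup_xY_x$. A vertex *kills* the object if, for some $x\in K$, it is adjacent to $x$ and has no neighbour in $Y_x$.

Among any $M$ objects there are two, $(K,(Y_x))$ and $(K',(Y'_x))$, whose obstacles are not anticomplete. Obstacles have no isolated vertices, so there is an edge $xx'$ with $x\in K$ and $x'\in K'$.

If $x'$ does not kill the first object, it has a neighbour $y\in Y_x$. Since $Y$ is independent, $y$ has no neighbour in $Y'_{x'}$. So $y$ kills the second object. This verifies the hypothesis of Lemma 10.

There are $n^{O(1)}$ objects, with supports of size $O(1)$. By Lemma 10 and (1), at most $2^{O(L)}$ vertices kill them all. Let $A_D$ be the union of these sets over the $\kappa$ colour classes.

For each class $Y$, the vertices shadowed by subsets of $Y$ form a clear set. Indeed, an obstacle among them would give an object that no anchor kills. Each of these $\kappa$ sets is therefore $\xi$-colourable. ∎

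### 5.4. The requests

Let $D$ be a part at time $iL$. Let $B_D$ be the union of the sets $A_{D'}$ over the parts $D'\supseteq D$ at times $0,L,\dots,(i-1)L$. This set is known at time $iL$ and consists of vertices already exposed. Its size is at most $2^{O(L)}$, by (1).

A *spider* at $D$ is an induced subgraph on seven distinct vertices $z,x_1,x_2,x_3,a_1,a_2,a_3$ whose edges are exactly $zx_j$ and $x_ja_j$ for $j=1,2,3$. We require that:

- the *centre* $z$ lies in $V(D)$;
- $x_1,x_2,x_3$ lie in one colour class of $Y_D$;
- $a_1,a_2,a_3$ lie in $B_D$.

**Claim 13.** *There is a set $E_D\subseteq Y_D$ of size at most $2^{O(L)}$ that contains a neighbour of the centre of every spider at $D$.*

*Proof.* Assume that spiders exist, and use them as objects in Lemma 10. The support of a spider is $\{x_1,x_2,x_3\}$. A vertex kills a spider if it is adjacent to the centre.

In a sequence of $M=r\kappa|B_D|^3$ spiders, some $r$ use the same colour class and the same ordered triple $(a_1,a_2,a_3)$. Suppose that no support vertex of one of them kills another. Then their centres are distinct and their supports are disjoint. Three of the centres are pairwise nonadjacent. The nine support vertices of these three spiders are independent, as they have the same colour. The three spiders therefore induce $K_{3,3}$ with every edge subdivided once, contrary to (T1).

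So Lemma 10 applies. There are at most $n^7$ spiders, and (1) gives the bound. ∎

Add $B_D\cap Y_D$ to $E_D$. Let $Z_D$ be the set of vertices of $V(D)$ with a neighbour in $E_D$. Then:
$$\text{a vertex of }V(D)\setminus Z_D\text{ has no neighbour in }B_D\text{ and is not the centre of a spider at }D.\tag{2}$$

For each colour $j$, the regions of the vertices of colour $j$ in $E_D$ form a family $\mathcal P_j$ of disjoint pins. The sets $Z_D^j=V(D)\cap U(\mathcal P_j)$ cover $Z_D$.

Each obstacle $K\subseteq Z_D^j$ of the system for $\mathcal P_j$ determines a subtree $\bigcup_{v\in K}T_v$ of $D$. Disjoint subtrees come from anticomplete obstacles. For subtrees of a tree, the minimum size of a hitting set equals the maximum number of disjoint members. So at most $7|E_D|^4$ nodes hit all these subtrees.

**The part $D$ requests these nodes, for every colour $j$.** It makes at most $2^{O(L)}$ requests. The implied constant depends only on $\omega$, and in particular not on $g$. We fix $\gamma$ so that this number is at most $2^{\gamma L}$.

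By time $(i+g)L$, each of the obstacles just considered has an exposed vertex. So the unexposed vertices of each $Z_D^j$ form a clear set. Hence:
$$\text{the vertices of }Z_D\text{ not yet exposed at time }(i+g)L\text{ are }\kappa\xi\text{-colourable}.\tag{3}$$

### 5.5. Marked vertices

Let $D$ be a part at time $iL$. We *mark* $x\in W_D$ if at least one of the following holds:

- $x$ is shadowed;
- $i\ge g$ and $x\in Z_{D'}$, where $D'\supseteq D$ is the part at time $(i-g)L$.

Let $S_L$ be the set of vertices marked at scale $L$. Put
$$C=g+(g+1)(2\kappa)^{r+1}\le\xi^{O(1)}.$$

**Claim 14.** *The marked vertices of any one window are $2\kappa\xi$-colourable. Every unmarked vertex has unmarked neighbours in at most $C$ earlier windows.*

*Proof.* The first statement follows from Claim 12 and (3), since the sets $W_D$ in one window are pairwise anticomplete.

Suppose that an unmarked vertex $z$ in window $i$ violates the second statement. For $j\le i$, let $D_j$ be the part at time $jL$ containing $T_z$. A neighbour of $z$ in an earlier window $h$ lies in $V(D_j)$ for $j\le h$, and in $Y_{D_j}$ for $h<j\le i$.

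Choose $(2\kappa)^{r+1}$ unmarked neighbours of $z$ from distinct windows whose indices are less than $i-g$ and congruent modulo $g+1$. At least $(2\kappa)^r$ of them have the same colour in $Y_{D_{i-g}}$. Keep only these.

Now repeat the following $r$ times. Set aside the remaining vertex with the largest window index, say $h$. Among the others, keep only those of the most frequent colour in $Y_{D_h}$. From at least $(2\kappa)^s$ vertices, with $s\ge1$, this leaves at least $(2\kappa)^{s-1}$.

We obtain vertices $x_1,\dots,x_r$ in windows $h_1<\dots<h_r<i-g$, with consecutive indices differing by more than $g$. For each $j$, the set $\{x_1,\dots,x_{j-1}\}$ is monochromatic in $Y_{D_{h_j}}$. Since $x_j$ is not shadowed, it has a neighbour $a_j\in A_{D_{h_j}}$ adjacent to none of $x_1,\dots,x_{j-1}$.

Let $l>j$. Then $h_l-g>h_j$, so $a_j\in B_{D_{h_l-g}}$. As $x_l$ is unmarked, it lies in $V(D_{h_l-g})\setminus Z_{D_{h_l-g}}$. By (2), $a_j$ is not adjacent to $x_l$. In the same way, $a_j\in B_{D_{i-g}}$ and $a_j$ is not adjacent to $z$.

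Thus $x_j$ is the only neighbour of $a_j$ among $z,x_1,\dots,x_r$. In particular, the vertices $a_j$ are distinct and differ from all the $x_l$. They also differ from $z$, being exposed earlier. Three of them are pairwise nonadjacent. Together with the corresponding $x_j$ and with $z$, they form a spider at $D_{i-g}$ centred at $z$. This contradicts (2), because $z$ is unmarked. ∎

### 5.6. Combining the scales

The layer $V$ is covered by the sets
$$V\setminus S_{L_0},\qquad S_L\setminus S_{2L}\quad(L_0\le L<L_1),\qquad S_{L_1}.$$

Suppose that a set $X\subseteq V\setminus S_L$ intersects each window of scale $L$ in an $s$-colourable set. Split $X$ into $s$ sets, each intersecting every window in an independent set. By Claim 14, each of them is $C$-graded, with the window index as its colouring. We now treat the three kinds of sets.

- The vertices exposed in one step are $\kappa$-colourable, since within each part they lie in at most two bags. So each window of scale $L_0$ is $\kappa L_0$-colourable. Hence $V\setminus S_{L_0}$ is a union of $\kappa L_0$ sets that are $C$-graded.
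- A window of scale $2L$ consists of two windows of scale $L$. By Claim 14, its intersection with $S_L$ is $4\kappa\xi$-colourable. Hence $S_L\setminus S_{2L}$ is a union of $4\kappa\xi$ sets that are $C$-graded.
- At scale $L_1$ there is only one nonempty window. So $S_{L_1}$ is a union of $2\kappa\xi$ independent sets.

Both $L_0$ and the number of scales are $O(\log\log n)$, and $\kappa=O(\xi)$. We have therefore covered $V$ by $O(\xi^2\log\log n)$ sets that are $C$-graded. This proves Proposition B, and with it Theorems 1 and 2. ∎
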